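\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\ip}[2]{\langle #1\mid #2\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Failure of soliton resolution for critical heat flows]{Failure of soliton resolution for energy-critical heat flows without radial symmetry}
\author{Claude}
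\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Soliton Resolution Conjecture, with profiles independent of time, is false for the energy-critical nonlinear heat equation in dimensions $3\le D\le 6$: a single global solution can accumulate at a continuum of pairwise inequivalent solitons. For the harmonic map heat flow from $\R^2$ to the round sphere, even the number of bubbles can depend on the sequence of times. We construct a smooth solution that has one bubble along one sequence and four along another.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Setting of the Problem}
This paper concerns the long-time behavior of the energy-critical nonlinear heat equation on $\R^D$,
\begin{equation}\label{NLH}
\p_tu=\Delta u+f(u),\qquad f(u):=|u|^{p-1}u,\qquad p:=\frac{D+2}{D-2},
\end{equation}
and of the harmonic map heat flow for maps $u(t):\R^2\to S^2\subset\R^3$,
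\begin{equation}\label{HM}
\p_tu=\cT(u):=\Delta u+|\nabla u|^2u .
\end{equation}
Both are gradient flows of scale-invariant energies.

A \emph{soliton} of \eqref{NLH} is a nonzero $Q\in\dot H^1(\R^D)$ with $-\Delta Q=f(Q)$. Two solitons are \emph{equivalent} if they differ by translations, dilations, orthogonal maps and a sign. For a global solution bounded in $\dot H^1$, the Soliton Resolution Conjecture predicts that
\begin{equation}\label{SRC}
u(t,x)=\sum_{j=1}^N\lambda_j(t)^{-\frac{D-2}2}Q_j\Big(O_j(t)\frac{x-x_j(t)}{\lambda_j(t)}\Big)+o_{\dot H^1}(1)\quad\text{as }t\to\infty .
\end{equation}
Here $N$ and the solitons $Q_j$ do not depend on $t$, and $\lambda_j/\lambda_k+\lambda_k/\lambda_j+|x_j-x_k|/\lambda_j\to\infty$ for $j\ne k$. We allow orthogonal matrices $O_j(t)$, which only weakens the conjecture. For \eqref{HM} the prediction is the same, with nonconstant finite energy harmonic maps as the bubbles.

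The stationary equation has more symmetries than \eqref{NLH}. Every M\"obius transformation $\Theta$ acts on solitons by $Q\mapsto|\det d\Theta|^{\frac{D-2}{2D}}Q\circ\Theta$, and we call the orbit of $Q$ its \emph{conformal class}. Following \cite{DKM}, $Q$ is \emph{nondegenerate} if the kernel of $-\Delta-f'(Q)$ in $\dot H^1$ is the tangent space of this orbit. This property is shared by the whole class. Musso and Wei \cite{MW} proved that nondegenerate sign-changing solitons exist for every $D\ge3$, among those constructed in \cite{DMPP}.

\subsection{Statement of the Main Results}
\begin{thm}[The profile need not converge]\label{thm:NLH}
Let $3\le D\le6$. There exist a global solution $u\in C([0,\infty);\dot H^1)$ of \eqref{NLH}, numbers $s_-<0<s_+$, and a $C^1$ curve of solitons $Q^s$ with $\lim_{|x|\to\infty}|x|^{D-2}Q^s(x)=s$, such that:
\begin{enumerate}
\item[(i)] the trajectory of $u$ is precompact in $\dot H^1$, and its set of limit points as $t\to\infty$ is $\{Q^s:s_-\le s\le s_+\}$;
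\item[(ii)] the solitons $Q^s$, $0\le s\le s_+$, are pairwise inequivalent;
\item[(iii)] $u$ has no decomposition of the form \eqref{SRC}.
\end{enumerate}
The curve can be taken in the conformal class of any nondegenerate sign-changing soliton.
\end{thm}

\begin{thm}[The number of bubbles need not converge]\label{thm:HM}
There exist a smooth global finite energy solution $u$ of \eqref{HM} and sequences $t_n,t_n'\to\infty$ such that:
\begin{enumerate}
\item[(i)] $\|\nabla(u(t_n)-\Omega^*)\|_{L^2}\to0$ for a harmonic map $\Omega^*$ of degree four;
\item[(ii)] there are harmonic maps $\Omega^1,\dots,\Omega^4$ of degree one, scales $\lambda_n\to0$, and points $z_{j,n}$ with four distinct limits, for which
\[
\Big\|\nabla\Big(u(t_n')-\sum_{j=1}^4\Omega^j\Big(\frac{\cdot-z_{j,n}}{\lambda_n}\Big)\Big)\Big\|_{L^2}\to0 .
\]
\end{enumerate}
\end{thm}

\begin{rem}
The conjecture is true under symmetry. Jendrej and Lawrie \cite{JL} proved it for equivariant solutions of \eqref{HM}, and Aryan \cite{Ar1} for radial solutions of \eqref{NLH}. These theorems underlie the classification results in \cite{KM,Kim,JK}; see also \cite{KM2} for nonradial configurations of ground states.

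Without symmetry, Jendrej, Lawrie and Schlag \cite{JLS} for \eqref{HM}, and Aryan \cite{Ar2} for \eqref{NLH}, proved that every sequence of times has a subsequence along which a bubble decomposition holds. For nonnegative solutions of \eqref{NLH} the profiles do not depend on the sequence \cite{Ar2}. The general case was left open in both papers. Our theorems show that the dependence on the sequence cannot be removed.
\end{rem}

\begin{rem}
The closest earlier work is that of Chen, Holmer and Shen \cite{CHS3,CHS5}. They showed that radiation can move a sign-changing soliton within its conformal class, and thereby disproved fixed-profile resolution for the energy-critical \emph{wave} equation in dimensions three and five. Theorem~\ref{thm:NLH} establishes this phenomenon for a dissipative equation. In \cite{CHS3}, small quadratic impulses change the shape over long time intervals. A heat flow has no inertia, and we use a sustained linear forcing instead, which for $D=3,4$ acts through a zero-energy resonance.

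The paper \cite{CHS3} proposes a weaker conjecture, in which each profile may vary within a fixed conformal class. Theorem~\ref{thm:NLH} is compatible with it. Theorem~\ref{thm:HM} shows that its analogue for \eqref{HM} is false.
\end{rem}

\begin{rem}
Slowly decaying data are known to make the \emph{scale} of a steady state oscillate. See Pol\'a\v cik and Yanagida \cite{PY} for supercritical heat equations, Gustafson, Nakanishi and Tsai \cite{GNT} for $2$-equivariant solutions of \eqref{HM}, and Harada \cite{Ha} for \eqref{NLH} with $D=6$. From these works, and from \cite{FK,DMW}, we borrow the use of the tail as a control. Topping \cite{To1,To2} constructed harmonic map flows with nonunique asymptotics using specially designed targets. In Theorem~\ref{thm:HM} the target is the round sphere.
\end{rem}

\begin{rem}
Our examples are global in time and rely on slowly decaying tails. They say nothing about finite time blow-up or rapidly decaying data. For $D\ge7$, the bound $\|e^{t\Delta}v_0\|_{L^\infty}\lesssim t^{-(D-2)/4}\|v_0\|_{\dot H^1}$ is integrable at infinity, so the mechanism of Theorem~\ref{thm:NLH} is unavailable; compare \cite{CMR}. We do not decide the conjecture in these cases.
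\end{rem}

\subsection{Summary of the Proof}
In both problems, radiation at the scale $\sqrt t$ pushes the bubble along a fixed curve of stationary solutions, at a speed $O(1/t)$ whose sign we choose. The distance traveled can be infinite although the dissipated energy is finite. We must find a curve along which the shape changes, and a true solution that follows it.

For \eqref{NLH}, the radiation couples to the coefficient $A(Q)=\lim|x|^{D-2}Q(x)$. Sending a regular point of the nodal set to infinity gives a soliton at which $A=0$ and $dA\ne0$. The symmetries of the flow preserve the condition $A=0$, so any motion that changes $A$ changes the shape. In Section~\ref{sec:approx} we construct the curve and an approximate solution oscillating along it, with an error $O(t^{-1-1/40})$ in $L^2$.

In Section~\ref{sec:exact} we remove the error. Since the initial data are not prescribed, each spectral component of the linearized equation can be integrated from its own initial time. This treats unstable modes, the kernel and resonances together. A change of variables along the conformal class then makes the nonlinear terms perturbative.

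For \eqref{HM} we use the rational maps $az^2/(z^4-b)$, which split into four bubbles as $a\to0$. The radiation moves $(a,b)$ along the gradient lines of $a$, and these lines reach $a=0$. In Section~\ref{sec:HM} we show that any compact piece of such a line can be traversed at an arbitrarily small cost in energy. Section~\ref{sec:concl} completes both proofs.

\subsection{Notation}
\begin{itemize}
\item $\|\cdot\|$ and $\ip\cdot\cdot$ are the norm and inner product of $L^2$ in space. We write $r=|x|$, $\jx=(1+r^2)^{1/2}$ and $2^*=2D/(D-2)$.
\item $\chi\ge0$ is a smooth radial function, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$, and $\chi_R=\chi(\cdot/R)$.
\item A dot denotes $d/dt$. In Sections~\ref{sec:approx} and~\ref{sec:exact}, implicit constants are independent of the small parameter $\delta$ and of the initial time.
\end{itemize}

\section{Preliminaries}
\subsection{Local Cauchy Theory}\label{sec:cauchy}
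Equation \eqref{NLH} is locally well posed in $\dot H^1$, and its solutions are classical for positive times \cite{BC}. A distributional solution $u\in L^\infty((T,\infty);\dot H^1)$ with $f(u)\in L^2_{\rm loc}([T,\infty);L^2)$ satisfies Duhamel's formula and lies in $C([T,\infty);\dot H^1)$. It is therefore a solution in this sense.

For \eqref{HM} we use Struwe's small energy estimate \cite{St} in the following form. The maximum principle for $|\nabla u|^2$ covers an initial interval of length $cM^{-2}$, and the interior estimate applies afterwards.

\begin{lem}\label{lem:struwe}
There is $\varepsilon_0>0$ with the following property. Let $u$ be a smooth solution of \eqref{HM} on $[T,T_1)$, with derivatives bounded on compact time intervals. If $\|\nabla u(T)\|_{L^\infty}\le M$ and $\|\nabla u(t)\|_{L^2(B(x,r_0))}\le\varepsilon_0$ for all $t,x$, then $|\nabla u|\le C(M,r_0)$.
\end{lem}

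\subsection{The Conformal Family}
Until the end of Section~\ref{sec:exact} we assume $3\le D\le6$. Then $p\ge2$, so
\begin{equation}\label{fprime}
|f'(a)-f'(b)|\lesssim(|a|+|b|)^{p-2}|a-b| .
\end{equation}
Put $\omega:=\jx^{2-D}$, so that $\omega^{p-1}=\jx^{-4}$. For a soliton $Q$, the function $\hat Q:=Q/\omega$ is an $H^1$ solution of the Yamabe equation on $S^D=\R^D\cup\{\infty\}$. By \cite{Tr} and Schauder theory it is $C^3$. For $D=4$ the nonlinearity is a polynomial, and $\hat Q$ is real analytic. Set $A(Q):=\hat Q(\infty)$. The divergence theorem gives
\begin{equation}\label{flux}
\int f(Q)=c_DA(Q),\qquad c_D:=(D-2)|S^{D-1}| .
\end{equation}

Fix a nondegenerate sign-changing soliton $Q$. Hopf's lemma, applied to a ball in $\{Q>0\}$ that touches the nodal set, gives a point where $Q=0$ and $\nabla Q\ne0$. After a rotation of $S^D$ we may assume
\[
\hat Q(\infty)=0,\qquad d\hat Q(\infty)\ne0 .
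\]
The first condition gives $|Q|\lesssim\jx^{1-D}$, hence $|f'(Q)|\lesssim\jx^{-5}$. The second shows that $dA\ne0$ on the tangent space of the conformal class, because rotations of $S^D$ are M\"obius maps.

Parametrize the class near $Q$ by exponentiating a complement to the Lie algebra of the stabilizer, and then take $A$ as the first coordinate. We obtain solitons $Q_\xi$, for small $\xi\in\R^m$, with
\[
Q_0=Q,\qquad A(Q_\xi)=\xi_1 .
\]
The map $\xi\mapsto\hat Q_\xi\in C^1(S^D)$ is $C^2$, and is analytic if $D=4$. In particular $|\p_\xi^kQ_\xi|\lesssim\omega$ for $k\le2$, and $\xi\mapsto Q_\xi\in\dot H^1$ is $C^2$. Write
\[
L_\xi:=-\Delta-f'(Q_\xi),\qquad L:=L_0,\qquad Z_j:=\p_{\xi_j}Q_\xi|_{\xi=0}.
\]
The $Z_j$ form a basis of the kernel of $L$ in $\dot H^1$, and
\begin{equation}\label{Zdecay}
|Z_j|+\jx|\nabla Z_j|\lesssim\jx^{1-D}\qquad(j\ge2).
\end{equation}
Fix $Y_j\in C_c^\infty$ with $\ip{Y_j}{Z_k}=\delta_{jk}$.

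For $D=3,4$ the function $Z_1$ is not in $L^2$, so we separate its tail. Let $\eta$ be a smooth radial probability density supported in the unit ball, and set
\[
(\Gamma,\Gamma_1):=\begin{cases}(\eta*r^{-1},\ \tfrac12\,\eta*r),&D=3,\\ (\eta*r^{-2},\ \tfrac12\,\eta*\log r),&D=4,\\ (0,0),&D=5,6,\end{cases}
\qquad P_\xi:=Q_\xi-\xi_1\Gamma .
\]
Let $\alpha:=\frac D2+\frac14$, and let $\cB\subset L^2$ be the Banach space of continuous functions with finite norm $\sup\jx^\alpha|h|$. Then
\begin{equation}\label{P}
\xi\mapsto P_\xi\in\cB\ \text{ is }C^2,\text{ and is analytic if }D=4 .
\end{equation}
For $D=5,6$ this holds because $\alpha\le D-2$. For $D=3,4$ we have $\Gamma=r^{2-D}$ for $r\ge1$. Hence $P_\xi=\omega(\hat Q_\xi-\hat Q_\xi(\infty))+\xi_1(\omega-\Gamma)$ and its $\xi$-derivatives are $O(\jx^{1-D})$, and $\alpha\le D-1$.

\subsection{The Linearized Operator}
\begin{lem}\label{lem:liouville}
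If $L\phi=0$, $\jx^{-4}\phi\in L^2$ and $\nabla\phi\in L^{2^*}$, then $\phi\in\operatorname{span}\{Z_j\}$.
\end{lem}
\begin{proof}
Since $\jx f'(Q)\phi\in L^2$, Hardy's inequality gives $\phi_1\in\dot H^1$ with $-\Delta\phi_1=f'(Q)\phi$. The difference $\phi-\phi_1$ is harmonic with gradient in $L^2+L^{2^*}$, so it is a constant $c$. Thus $L\phi_1=cf'(Q)$. Pairing with $Z_1$ and using the $\xi_1$-derivative of \eqref{flux}, we get $0=c\int f'(Q)Z_1=c\,c_D$. Hence $\phi\in\dot H^1$.
\end{proof}

\begin{lem}[Coercivity]\label{lem:coer}
If $g\in\dot H^1$, $\Delta g\in L^2$ and $\ip g{Y_j}=0$ for all $j$, then
\[
\|\Delta g\|+\|\jx^{-4}g\|\lesssim\|Lg\| .
\]
\end{lem}
\begin{proof}
The Sobolev and Hardy inequalities give $\|\nabla g\|_{L^{2^*}}+\|r^{-1}\nabla g\|\lesssim\|\Delta g\|$. Hardy's inequality with weight $r^{-8}$ outside the unit ball $B_1$ then gives $\|\jx^{-4}g\|\lesssim\|\Delta g\|+\|g\|_{L^2(B_1)}$.

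Suppose the lemma fails, and take $g_n$ with $\|\Delta g_n\|+\|\jx^{-4}g_n\|=1$ and $\|Lg_n\|\to0$. Every local weak limit vanishes, by Lemma~\ref{lem:liouville} and the orthogonality conditions. So $g_n\to0$ in $L^2_{\rm loc}$. As $|f'(Q)|\lesssim\jx^{-5}$, we get $\|f'(Q)g_n\|\to0$, and then $\|\Delta g_n\|\to0$. This contradicts the normalization.
\end{proof}

\section{An approximate solution of the nonlinear heat equation}\label{sec:approx}
\subsection{The Curve of Solitons}
The curve is selected by the solvability of the equation for the first correction.

\begin{lem}\label{lem:curve}
For small $|s|$ there exist a $C^1$ curve $\gamma(s)\in\R^m$ with $\gamma(0)=0$ and $\gamma_1(s)=s$, numbers $c(s)$, and functions $\varphi^s$, such that $Q^s:=Q_{\gamma(s)}$ satisfies
\begin{equation}\label{corr}
L_{\gamma(s)}\varphi^s+\p_sQ^s-\Gamma=f'(Q^s)\big(\Gamma_1+c(s)\big).
\end{equation}
The map $s\mapsto\varphi^s$ is bounded and Lipschitz for the norm
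\[
\sup_x\big(\jx^{\alpha-2}|\varphi|+\jx^{\alpha-1}|\nabla\varphi|+\jx^\alpha|\Delta\varphi|\big).
\]
The function $c$ is Lipschitz. It vanishes if $D=3$, is analytic if $D=4$, and is positive if $D=5,6$.
\end{lem}
\begin{proof}
For $h\in\cB$ let $Gh$ be the Newtonian potential of $h$. When $D=3$ we use the kernel $(|x-y|^{-1}-|y|^{-1})/4\pi$, so that $Gh(0)=0$. In all cases $-\Delta Gh=h$ and
\[
|Gh|+\jx|\nabla Gh|\lesssim\jx^{2-\alpha}\|h\|_{\cB}.
\]
Writing $\phi=Gh+c$, define $S_\xi:\cB\times\R\times\R^{m-1}\to\cB\times\R^m$ by
\[
S_\xi(h,c,\beta):=\Big(L_\xi\phi+\sum_{j\ge2}\beta_j\p_{\xi_j}Q_\xi,\ \big(\ip\phi{Y_j}\big)_{j\le m}\Big).
\]
By the Arzel\`a--Ascoli theorem, $h\mapsto f'(Q_\xi)Gh$ is compact on $\cB$. So $S_\xi$ is a compact perturbation of the identity. By \eqref{fprime} and \eqref{P} it is Lipschitz in $\xi$, and analytic if $D=4$.

Suppose $S_0(h,c,\beta)=0$, and let $Z=\sum_{j\ge2}\beta_jZ_j$. By \eqref{Zdecay} and $|\phi|\lesssim\jx^{1/4}$,
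\[
\ip Z{\chi_RZ}=-\ip\phi{L(\chi_RZ)}=O(R^{-3/4}).
\]
Thus $\beta=0$. Lemma~\ref{lem:liouville} gives $\phi=0$, so $h=0$ and $c=0$. It follows that $S_\xi$ is invertible for small $\xi$.

Let $(h,c,\beta)(\xi):=S_\xi^{-1}(f'(Q_\xi)\Gamma_1-\p_{\xi_1}P_\xi,0)$, and solve $\gamma'=(1,\beta(\gamma))$ with $\gamma(0)=0$. For $D\ge4$ take $\varphi^s=Gh$ and $c(s)=c$, evaluated at $\gamma(s)$. For $D=3$ take $\varphi^s=Gh+c$ and $c(s)=0$; this is allowed since $\alpha<2$. We obtain \eqref{corr} and the stated regularity.

Finally let $D=5,6$ and $Z=\p_sQ^s|_{s=0}\in L^2$. Pair \eqref{corr} at $s=0$ with $\chi_RZ$. The first term is $O(R^{2-\alpha})$, and in the limit $\|Z\|^2=c(0)c_D$. So $c(0)>0$.
\end{proof}

\subsection{The Radiation}
Let $\nu=1,\frac12,0,0$ for $D=3,4,5,6$ respectively, and put
\[
\overline V:=\frac{\delta\,\jx^\nu}{t+r^2}.
\]

\begin{lem}\label{lem:rad}
For every small $\delta>0$ there are a $C^{1,1}$ function $s(t)$ and a function $v(t,x)$, defined for large $t$, such that:
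\begin{enumerate}
\item[(a)] $|s|+t|\dot s|+t^2|\ddot s|\lesssim\delta$, and $\liminf_{t\to\infty}s<0<\limsup_{t\to\infty}s$;
\item[(b)] $\p_tv-\Delta v$ equals $-\dot s\,\Gamma$ if $D\le5$, and equals $f(v)$ if $D=6$;
\item[(c)] $|v|\lesssim\overline V$ and $\|v(t)\|_{\dot H^1}\to0$;
\item[(d)] $|v-\dot s(\Gamma_1+c(s))|\lesssim t^{-5/4}$ for $r\le t^{1/10}$.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{The case $D=3$.} Take $s=\delta\sin\log t$. The solution of the heat equation on $\R$ with data $|y|^{2i}$ is self-similar. Its value at $(t,y)=(1,0)$ is a nonzero multiple of the Gamma function at $\frac12+i$, and so is nonzero. After normalization we get a caloric function
\[
\psi(t,y)=\delta\im\big(t^i\Psi(y/\sqrt t)\big),\qquad\psi(t,0)=s(t),
\]
where $\Psi$ is even, $\Psi$ and its derivatives are bounded, and $|\Psi'(y)|\lesssim\langle y\rangle^{-1}$. Put $v^0=(\psi(t,r)-s(t))/r$. Then
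\[
(\p_t-\Delta)v^0=-\frac{\dot s}r,\qquad|v^0|\lesssim\delta\min\Big(\frac rt,\frac1r\Big),\qquad v^0=\frac12\dot s\,r+O(t^{-2}r^3).
\]
Moreover $\|\nabla v^0\|^2=4\pi\int_0^\infty(\p_r\psi)^2dr\lesssim t^{-1/2}$. So $v=\eta*v^0$ has the required properties.

\smallskip
\emph{The case $D=4$.} Take $s=\delta\sin\log t$ for $t>0$ and $s=0$ for $t\le0$. Put
\[
v^0(t,x):=\int_0^\infty\frac{s(t-\tau)-s(t)}{4\tau^2}\,e^{-r^2/4\tau}\,d\tau .
\]
This is the heat potential of a point source of strength $4\pi^2s(t)$, minus $s(t)r^{-2}$. Hence $(\p_t-\Delta)v^0=-\dot s\,r^{-2}$ in distributions. By scaling, $v^0=\delta\im(t^{i-1}\Psi(r/\sqrt t))$, where now
\[
\Psi(y)=\int_0^\infty k(\tau)e^{-y^2/4\tau}d\tau,\qquad k(\tau)=\frac{(1-\tau)^i\mathbf 1_{\tau<1}-1}{4\tau^2}.
\]
Since $|k|\lesssim\min(\tau^{-1},\tau^{-2})$, we have $|\Psi|\lesssim y^{-2}$ and $|\Psi'|\lesssim y^{-1}\langle y\rangle^{-2}$. In particular $\|\nabla v^0\|\lesssim t^{-1/2}$. The function $k+\frac i{4\tau}\mathbf 1_{\tau<1}$ is bounded and integrable, so $\Psi(y)=\frac i2\log y+c_0+O(y)$ for $y\le2$, with a constant $c_0\in\C$. Thus for $r\le\sqrt t$,
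\begin{equation}\label{v4}
\eta*v^0=\dot s\,\Gamma_1+b_0(t)+O(\delta t^{-3/2}\jx),\qquad b_0:=-\tfrac14\dot s\log t+\delta\im(c_0t^{i-1}).
\end{equation}

We add a caloric function whose value at the origin is $c(s)\dot s-b_0$. This expression has a primitive $H(t)$, equal to $\int_0^{s(t)}c$ plus a linear combination of $\delta t^{\pm i}$ and $\delta t^{\pm i}\log t$. On the slit plane $|\arg t|\le\pi$ we have $|s(t)|\le\delta\cosh\pi$. Since $c$ is analytic and $\delta$ is small, $H$ extends holomorphically there, with $|H|\lesssim\delta(1+|\log|t||)$. Define the caloric function
\[
h(t,x):=\frac1\pi\int_0^\infty\frac{\im H(\tau e^{i\pi})}{(t+\tau)^2}\,e^{-r^2/4(t+\tau)}\,d\tau .
\]
Cauchy's formula on a keyhole contour gives $h(t,0)=H'(t)$. Also
\[
|\nabla^jh|\lesssim\delta\,(t+r^2)^{-1-j/2}\log(t+r^2),\qquad j=0,1 .
\]
Set $v=\eta*v^0+h$. By \eqref{v4}, for $r\le\sqrt t$,
\[
v=\dot s(\Gamma_1+c(s))+O(\delta\jx t^{-3/2}\log t).
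\]
For $r\ge\sqrt t$ we have $|v|\lesssim\delta r^{-2}\log r$. These bounds and the gradient estimates give (c) and (d).

\smallskip
\emph{The cases $D=5,6$.} Let $\mu(r)$ be smooth, equal to $0$ for $r\le3$ and to $\cos(\log\log r)/\log r$ for $r\ge4$. Put $v_0=(D-2)\delta r^{-2}\mu(r)\in\dot H^1$ and $h=e^{t\Delta}v_0$. The integral of the heat kernel over times in $(0,t)$ is $c_D^{-1}r^{2-D}\kappa(r/\sqrt t)$, where $\kappa-\mathbf 1_{(0,1)}\in L^1(dy/y)$. Since $\mu\to0$ at infinity, dominated convergence gives
\begin{equation}\label{osc}
\int_0^th(t',0)\,dt'=\delta\int_0^\infty\mu(r)\kappa\Big(\frac r{\sqrt t}\Big)\frac{dr}r=\delta\sin\log\log\sqrt t+\mathrm{const}+o(1).
\end{equation}
Let $v=h$ if $D=5$, and let $v$ solve \eqref{NLH} with data $v_0$ if $D=6$. We have
\[
(\p_t-\Delta)(1+t+r^2)^{-1}\ge(2D-9)(1+t+r^2)^{-2}.
\]
By comparison, $v$ is global and $|v|\lesssim\delta/(1+t+r^2)$. Parabolic regularity at the scale $\sqrt t$ gives $|\nabla v|\lesssim\delta t^{-3/2}$ and $|\p_tv|\lesssim\delta t^{-2}$.

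For $D=6$, Rellich's inequality gives $\|f(v)\|\lesssim\delta\|r^{-2}v\|\lesssim\delta\|\Delta v\|$. Testing the equation with $\Delta v$ shows that $\Delta v$, $r^{-2}v$ and $f(v)$ lie in $L^2_{t,x}$. By Duhamel's formula, $\|v(t)\|_{\dot H^1}\to0$ and
\[
\int_0^\infty|v-h|(t,0)\,dt\le c_6^{-1}\iint r^{-4}v^2\,dx\,dt<\infty .
\]
So in both dimensions (c) holds, and $\int_0^tv(t',0)dt'$ has the asymptotics in \eqref{osc} for some constant. Subtract this constant, and define $s(t)$ for large $t$ by
\[
\int_0^{s(t)}c=\int_0^tv(t',0)\,dt'-\mathrm{const}.
\]
This is possible because $c>0$. Then $c(s)\dot s=v(t,0)$, and (a) and (d) follow.
\end{proof}

\subsection{The Error}
With $s=s(t)$ and $\rho:=t^{1/10}$, set
\[
U:=Q^s+V,\qquad V:=v+\dot s\,\chi_\rho\varphi^s .
\]
Then $|V|\lesssim\overline V$ and $\|V(t)\|_{\dot H^1}\to0$. Let $\cV:=\omega^{p-2}\overline V+\overline V{}^{p-1}$. We have $\omega^{p-2}=\jx^{D-6}$ and $\overline V\le\delta\min(t^{-1}\jx^\nu,\jx^{\nu-2})$. In each of the four dimensions this gives $\cV\lesssim\delta t^{-1}\jx^{(D-6)/2}$. Consequently
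\begin{equation}\label{pot}
\cV\lesssim\delta t^{-1},\qquad\omega\cV\lesssim\delta t^{-1}\jx^{-1-D/2},\qquad\cV\,\overline V\lesssim t^{-2}.
\end{equation}

\begin{prop}\label{prop:error}
The error $\cR:=\p_tU-\Delta U-f(U)$ satisfies $\|\cR(t)\|\lesssim t^{-1-1/40}$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:rad}(b),
\begin{align*}
\cR&=\dot s\big(\p_sQ^s-\Gamma-\chi_\rho\Delta\varphi^s\big)-\big(f(Q^s+V)-f(Q^s)-f(v)\big)+\cR_1,\\
\cR_1&:=\p_t(\dot s\chi_\rho\varphi^s)-\dot s\,[\Delta,\chi_\rho]\varphi^s-\mathbf 1_{D\le5}f(v).
\end{align*}
For $D\le5$ we have $\|f(v)\|\lesssim t^{D/4-p(1-\nu/2)}\le t^{-13/12}$. Hence
\[
\|\cR_1\|\lesssim t^{-2}\rho^2+t^{-1}\rho^{-1/4}+t^{-13/12}.
\]
For $r\ge\rho$, the first term of $\cR$ is $O(t^{-1}\jx^{-\alpha})$ by \eqref{P}. The second is $O(\omega\cV+\cV\,\overline V\mathbf 1_{r\le2\rho})$. By \eqref{pot}, their $L^2$ norms in this region are $O(t^{-1}\rho^{-1/4}+t^{-2}\rho^3)$.

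For $r\le\rho$, equation \eqref{corr} and Taylor's formula give
\[
\cR-\cR_1=f'(Q^s)\big(\dot s(\Gamma_1+c(s))-v\big)+O(\cV\,\overline V).
\]
Since $\jx^{-4}\in L^2$, Lemma~\ref{lem:rad}(d) bounds the $L^2$ norm here by $C(t^{-5/4}+t^{-2}\rho^3)$.
\end{proof}

\section{Correction to an exact solution}\label{sec:exact}
Let $\theta:=\frac12+\frac1{50}$ and $T\ge1$. For functions on $(T,\infty)\times\R^D$ define
\[
\|F\|_{\mathsf Y}^2:=\int_T^\infty t^{2\theta}\|F(t)\|^2dt,\qquad\|w\|_{\mathsf X}:=\|\p_tw\|_{\mathsf Y}+\|Lw\|_{\mathsf Y}+\|w/t\|_{\mathsf Y}.
\]
The time derivatives of $\|w\|^2$ and $\ip{Lw}w$ have $L^1(t,\infty)$ norm at most $2t^{1-2\theta}\|w\|_{\mathsf X}^2$. Both quantities therefore have limits, and these vanish when $\|w\|_{\mathsf X}<\infty$. Thus
\begin{equation}\label{trace}
\|w(t)\|_{H^1}\lesssim t^{-1/50}\|w\|_{\mathsf X}.
\end{equation}
The next lemma, a variant of the Lyapunov--Perron construction, uses only the self-adjointness of $L$.

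\begin{lem}\label{lem:linear}
The operator $\p_t+L:\mathsf X\to\mathsf Y$ has a linear right inverse $\mathsf S$, bounded uniformly in $T$.
\end{lem}
\begin{proof}
Extend $F$ by zero to $t>0$. By the spectral theorem it suffices to solve $\dot w+\mu w=F$, measurably in $\mu\in\R$, with uniform bounds on $t^{\theta-1}w$ and $\mu t^\theta w$ in $L^2(dt)$. We use Hardy's inequality
\[
\Big\|t^{\theta-1}\int_t^\infty|F|\Big\|_{L^2(dt)}\le(\theta-\tfrac12)^{-1}\|t^\theta F\|_{L^2(dt)}.
\]
For $\mu\le0$ take $w(t)=-\int_t^\infty e^{\mu(t'-t)}F(t')dt'$. Hardy's inequality bounds $t^{\theta-1}w$, and Young's convolution inequality bounds $\mu t^\theta w$.

For $\mu>0$ take $w(t)=\int_{1/\mu}^te^{-\mu(t-t')}F(t')dt'$. For $t\le1/\mu$ we have $|w|\le e\int_t^\infty|F|$ and $\mu\le1/t$, so Hardy's inequality gives both bounds. For $t\ge t'\ge1/\mu$ we have $t/t'\le1+\mu(t-t')$. So Young's inequality bounds $\mu t^\theta w$ on $t\ge1/\mu$, where also $1/t\le\mu$.
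\end{proof}

\begin{prop}\label{prop:exact}
If $\delta$ is small and $T=T(\delta)$ is large, there is a solution $u\in C([T,\infty);\dot H^1)$ of \eqref{NLH} with $\|u(t)-U(t)\|_{\dot H^1}\lesssim t^{-1/50}$.
\end{prop}
\begin{proof}
Let $\zeta(t):=\gamma(s(t))$, so that $|\zeta|+t|\dot\zeta|\lesssim\delta$. To $w\in\mathsf X$ we associate linearly
\[
\xi_j:=\ip w{Y_j},\qquad g:=w-\xi\cdot Z .
\]
Then $Lg=Lw$ and $\ip g{Y_j}=0$. We apply \eqref{trace}, Lemma~\ref{lem:coer}, and the Gagliardo--Nirenberg inequality $\|g\|_{L^{2p}}^p\lesssim\|\nabla g\|^{p-1}\|\Delta g\|$. They give
\begin{equation}\label{gb}
\begin{gathered}
|\xi(t)|+\|g(t)\|_{\dot H^1}\lesssim t^{-1/50}\|w\|_{\mathsf X},\\
\|\jx^{-4}g\|_{\mathsf Y}\lesssim\|w\|_{\mathsf X},\qquad\||g|^p\|_{\mathsf Y}\lesssim\|w\|_{\mathsf X}^p .
\end{gathered}
\end{equation}
For $\|w\|_{\mathsf X}\le\delta$ we set
\[
u:=Q_{\zeta+\xi}+V+g=U+w+\Phi,\qquad\Phi:=P_{\zeta+\xi}-P_\zeta-\xi\cdot\p P_0 .
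\]
Here $\p$ denotes the derivative in the parameter. The terms containing $\Gamma$ have canceled in $\Phi$, because $Q_\xi-P_\xi$ is linear in $\xi$. This keeps $\Phi$ in $L^2$ when $D=3,4$.

Since $Q_\zeta$ and $Q_{\zeta+\xi}$ are solitons, $u$ solves \eqref{NLH} exactly when
\begin{gather}
\p_tw+Lw=\cN-\p_t\Phi-\cR,\label{weq}\\
\cN:=f(u)-f(Q_{\zeta+\xi})-f(U)+f(Q_\zeta)-f'(Q)g .\notag
\end{gather}
Both $\cN$ and $\p_t\Phi$ vanish at $w=0$. We claim that they map the ball $\|w\|_{\mathsf X}\le\delta$ to $\mathsf Y$ with Lipschitz constant $O(\delta)$. It suffices to bound their pointwise derivatives in a direction $\tilde w$, with associated pair $(\tilde\xi,\tilde g)$.

The derivative of $\p_t\Phi$ is
\[
\p^2P_{\zeta+\xi}(\tilde\xi,\dot\zeta+\dot\xi)+(\p P_{\zeta+\xi}-\p P_0)\cdot\p_t\tilde\xi .
\]
By \eqref{P}, its $L^2$ norm is at most a constant times $\delta\|\tilde w\|/t+\|\p_tw\|\|\tilde w\|+\delta\|\p_t\tilde w\|$. By \eqref{trace}, its $\mathsf Y$ norm is $O(\delta\|\tilde w\|_{\mathsf X})$.

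The derivative of $\cN$ is
\[
\big(f'(u)-f'(Q_{\zeta+\xi})\big)\big(\tilde g+\tilde\xi\cdot\p Q_{\zeta+\xi}\big)+\big(f'(Q_{\zeta+\xi})-f'(Q)\big)\tilde g .
\]
By \eqref{fprime}, it is bounded by a constant times
\[
\big(\cV+\omega^{p-2}|g|+|g|^{p-1}\big)\big(|\tilde g|+\omega|\tilde\xi|\big)+\delta\jx^{-4}|\tilde g| .
\]
We use $|\tilde g|\lesssim|\tilde w|+\omega|\tilde\xi|$ and the elementary inequalities
\[
\omega|g|^{p-1}\le\jx^{-4}|g|+|g|^p,\qquad\omega^{p-2}|g|\le\delta\jx^{-4}+\delta^{2-p}|g|^{p-1}.
\]
The bound becomes
\[
\cV\big(|\tilde w|+\omega|\tilde\xi|\big)+\big(\jx^{-4}|g|+|g|^p\big)|\tilde\xi|+\delta\jx^{-4}|\tilde g|+\delta^{2-p}|g|^{p-1}|\tilde g| .
\]
Each term has $\mathsf Y$ norm $O(\delta\|\tilde w\|_{\mathsf X})$. For the first we use \eqref{pot}, and for the second and third we use \eqref{gb}. For the last, H\"older's inequality and \eqref{gb} give $\||g|^{p-1}\tilde g\|_{\mathsf Y}\lesssim\delta^{p-1}\|\tilde w\|_{\mathsf X}$. This proves the claim.

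Fix $\delta$ small. By Proposition~\ref{prop:error}, $\|\cR\|_{\mathsf Y}\to0$ as $T\to\infty$. So for large $T$, the map $w\mapsto\mathsf S(\cN-\p_t\Phi-\cR)$ is a contraction of the ball. Its fixed point solves \eqref{weq}. By \eqref{gb}, $u$ satisfies the stated estimate and $f(u)\in L^2_{\rm loc}([T,\infty);L^2)$. Section~\ref{sec:cauchy} now applies.
\end{proof}

\section{Steering the harmonic map heat flow}\label{sec:HM}
This section is independent of Sections~\ref{sec:approx} and~\ref{sec:exact}, and reuses some of their letters. We write $E(w)=\frac12\|\nabla w\|^2$, and identify $x\in\R^2$ with $z=re^{i\vartheta}\in\C$.

\subsection{A Family of Rational Maps}
Call a map $w=(w',w_3):\C\to\C\times\R=\R^3$ \emph{symmetric} if
\[
w(iz)=(-w'(z),w_3(z)),\qquad w(\bar z)=(\overline{w'(z)},w_3(z)).
\]
For $q=(q_1,q_2)=(a,b)\in(0,\infty)^2$ put
\[
\Omega_q:=\Sigma\circ R_q,\qquad R_q(z):=\frac{az^2}{z^4-b},\qquad\Sigma(\zeta):=\frac{(2\zeta,1-|\zeta|^2)}{1+|\zeta|^2}.
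\]
This is a symmetric harmonic map of degree four and energy $16\pi$. Locally uniformly in $q$,
\[
|\p_q^k\nabla^j(\Omega_q-e_3)|\lesssim\jx^{-2-j}.
\]
We often write $\Omega$ for $\Omega_q$. Let $Z_j=\p_{q_j}\Omega$ and $G_{jk}=\ip{Z_j}{Z_k}$, and let $Z^1,Z^2$ be the basis of $\operatorname{span}\{Z_1,Z_2\}$ dual to $Z_1,Z_2$. These fields solve the Jacobi equation
\begin{equation}\label{jacobi}
\Delta Z+|\nabla\Omega|^2Z+2(\nabla\Omega\cdot\nabla Z)\Omega=0,\qquad Z\cdot\Omega=0 .
\end{equation}
Every solution of \eqref{jacobi} in $H^1(S^2)$ is a holomorphic section of $\Omega^*TS^2$ \cite{GW}. In other words, it equals $d\Sigma(R_q)\big[P(z)/(z^4-b)^2\big]$ for a polynomial $P$ of degree at most $8$. Symmetry forces $P$ to be a real combination of $z^2$ and $z^6$. So the symmetric solutions are spanned by $Z_1$ and $Z_2$.

If $w=\Omega+g$ takes values in $S^2$, then $w\cdot g=-\Omega\cdot g=\frac12|g|^2$ and
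\begin{equation}\label{tension}
\cT(w)=\Delta g+|\nabla\Omega|^2g+(2\nabla\Omega\cdot\nabla g+|\nabla g|^2)w .
\end{equation}

\begin{lem}[Coercivity]\label{lem:coerHM}
For each compact $K\subset(0,\infty)^2$ there is $\eta_0\in(0,\frac12)$ with the following property. Let $q\in K$, and let $w=\Omega_q+g$ be a symmetric map into $S^2$, with $g\in H^2$ and
\begin{equation}\label{ortho}
\ip g{\chi Z_1}=\ip g{\chi Z_2}=0,\qquad\|g\|_{L^\infty}+\|\nabla g\|\le\eta_0 .
\end{equation}
Then $\|g\|_*:=\|\Delta g\|+\|\jx^{-1}\nabla g\|+\|\jx^{-2}g\|\le C(K)\|\cT(w)\|$.
\end{lem}
\begin{proof}
By symmetry, $\nabla g$ and $g'$ have mean zero on circles centered at the origin. Hence $\|r^{-2}g'\|\le\|r^{-1}\nabla g\|\le\|\Delta g\|$. For large $r$, the identity $g\cdot(w+\Omega)=0$ gives $|g_3|\le2|g'|$. With Poincar\'e's inequality on a large disc, we obtain $\|g\|_*\lesssim\|\Delta g\|$.

Suppose the lemma fails along a sequence $g_n$, with $\eta_0\to0$ and convergent parameters. Let $Z$ be a weak limit of $g_n/\|g_n\|_*$. In \eqref{tension} we have $\||\nabla g_n|^2\|\lesssim\|\nabla g_n\|\|\Delta g_n\|$. After normalization, the terms containing $\nabla\Omega$ converge strongly in $L^2$. So $Z$ is a nonzero symmetric solution of \eqref{jacobi}, with $\|Z\|_*<\infty$ and $\jx^2\Delta Z\in L^2$.

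By Hardy's inequality for functions with zero circular means, there is a function $H$ with the symmetries of $Z'$ such that $\Delta H=\Delta Z'$ and $\nabla H,\,H/r\in L^2$. The harmonic function $Z'-H$ lies in $\jx^2L^2$. So it is constant, and it vanishes by symmetry. For large $r$, the third component of $Z$ is determined by $Z'$ through $Z\cdot\Omega=0$. Hence $Z\in H^1(S^2)$, and \eqref{jacobi} holds across infinity because a point has zero capacity. Thus $Z\in\operatorname{span}\{Z_1,Z_2\}$. The orthogonality conditions give $\chi Z=0$, so $Z=0$ by analyticity. This is a contradiction.
\end{proof}

Let $X$ be $8\pi$ times the gradient of the function $a$ in the metric $(G_{jk})$.

\begin{lem}\label{lem:lines}
There is a nonempty open set $\cU\Subset(0,\infty)^2$ such that every integral curve of $X$ meeting $\cU$ contains points with $\frac12<b<2$ and $a$ arbitrarily small.
\end{lem}
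\begin{proof}
The field $X$ never vanishes and is orthogonal to $\p_b$. So its integral curves are the graphs of solutions of $db/da=-G_{12}/G_{22}$. We have
\[
G_{11}=\int\frac{4|z|^4|z^4-b|^2\,dx}{(|z^4-b|^2+a^2|z|^4)^2},\qquad G_{22}=\int\frac{4a^2|z|^4\,dx}{(|z^4-b|^2+a^2|z|^4)^2}.
\]
Let $a\le\frac12$ and $\frac12\le b\le2$. The zeros of $z^4-b$ are simple, so $G_{11}\lesssim|\log a|$ and $G_{22}\gtrsim1$. Hence $|db/da|\le(G_{11}/G_{22})^{1/2}\lesssim|\log a|^{1/2}$, which is integrable at $0$. Take $\cU=(\frac12a_0,a_0)\times(\frac34,\frac54)$ with $a_0$ small.
\end{proof}

\subsection{Rotating the Target}
Let $Jy=e_2\times y$. Let $\psi=e^{t\Delta}\psi_0$, where $\psi_0=\mu(r)\cos2\vartheta$ is smooth and bounded together with its derivatives. Then $u=e^{\psi J}w$ solves \eqref{HM} exactly when
\begin{equation}\label{gauged}
\p_tw=\cT(w)+\cF,\qquad\cF:=w_2\Big(2\sum_k\p_k\psi\;w\times\p_kw+|\nabla\psi|^2(e_2-w_2w)\Big).
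\end{equation}
Indeed, $\cF$ is the projection of $2\nabla\psi\cdot J\nabla w+|\nabla\psi|^2J^2w$ onto $T_wS^2$.

Fix $q^{(0)}\in\cU$. We always solve \eqref{gauged} with $w(0)=\Omega_{q^{(0)}}$. By the standard theory of semilinear parabolic systems, there is a unique maximal solution, with $w-e_3$ continuous in every $H^k$. It is symmetric, takes values in $S^2$, and can be continued as long as $\|\nabla w\|_{L^\infty}$ is bounded. On a compact time interval of existence, it persists under small perturbations of $\psi_0$ in $C^4$ and depends continuously on them in $H^3$. Since $w(t)$ has degree four,
\[
\cE(t):=E(w(t))-16\pi\ge0 .
\]

Let $\Pi:=\operatorname{Re}z^2$. The second order Taylor polynomial of $\psi(t)$ at the origin is $\beta(t)\Pi$. Differentiating the heat kernel gives, for $\mu\in C_c^\infty(0,\infty)$,
\begin{equation}\label{beta}
\beta(t)=\frac1{64t^3}\int_0^\infty e^{-r^2/4t}\mu(r)r^3\,dr,\qquad\int_0^\infty\beta\,dt=\frac14\int_0^\infty\mu\,\frac{dr}r .
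\end{equation}
The leading part of $\cF$ will be $\beta F_q$, where
\[
F_q:=2(e_2\cdot\Omega)\sum_k\p_k\Pi\;\Omega\times\p_k\Omega=O(\jx^{-4}).
\]
This is the tangential part of $2\nabla\Pi\cdot J\nabla\Omega=(\Delta+|\nabla\Omega|^2)(\Pi J\Omega)$. At infinity $J\Omega\to e_1$. Also $Z_1\cdot e_1=2r^{-2}\cos2\vartheta+O(r^{-4})$ and $Z_2=O(r^{-6})$. So Green's formula and \eqref{jacobi} give
\[
\ip{F_q}{Z_j}=\lim_{R\to\infty}\int_{r=R}\big(\p_r(\Pi J\Omega)\cdot Z_j-\Pi J\Omega\cdot\p_rZ_j\big)=8\pi\delta_{1j}.
\]
Equivalently,
\begin{equation}\label{force}
\ip{F_q}{Z^j}=X_j(q).
\end{equation}

\subsection{Moving along an Integral Curve}
\begin{defn}
Let $\psi_0=\mu(r)\cos2\vartheta$ with $\mu\in C_c^\infty(0,\infty)$. We say that $\psi_0$ \emph{leads to} $q$ if $w$ is global, $\|\nabla(w(t)-\Omega_q)\|\to0$ as $t\to\infty$, and
\[
\sup_{t\ge0}\big(\|w(t)-e_3\|+\|\nabla w(t)\|_{L^\infty}+t\,\cE(t)\big)<\infty .
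\]
\end{defn}
For example, $\psi_0=0$ leads to $q^{(0)}$. The convergence is then also uniform, by the interpolation inequalities
\begin{equation}\label{GN}
\|g\|_{L^4}^2\lesssim\|g\|\|\nabla g\|,\qquad\|g\|_{L^\infty}^3\lesssim\|g\|_{L^4}^2\|\nabla g\|_{L^\infty}.
\end{equation}

\begin{prop}\label{prop:move}
Suppose that $\psi_0$ leads to $q^-$, and let $q^+$ lie on the integral curve of $X$ through $q^-$. For all $\varepsilon>0$ and $k\in\mathbb N$ there is $\phi$ with $\|\phi\|_{C^k}+\|\nabla\phi\|\le\varepsilon$ such that $\psi_0+\phi$ leads to a point within $\varepsilon$ of $q^+$.
\end{prop}
\begin{proof}
\emph{Step 1: the perturbation.} Let $\gamma$ be the integral curve, with $\gamma(0)=q^-$ and $\gamma(\ell)=q^+$ for some $\ell\in\R$. Let $K$ be a compact neighborhood of the arc between these points. Fix $0\le\kappa\in C_c^\infty(1,2)$ with integral one, and set
\[
\phi:=\frac{4\ell}N\,\kappa\Big(\frac{\log r}N\Big)\cos2\vartheta .
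\]
As $N\to\infty$, $\phi$ tends to zero in every $C^k$, and $\|\nabla\phi\|^2\lesssim1/N$. From now on $\psi,\beta,w$ correspond to $\psi_0+\phi$. We take $T$ large, and then $N$ large depending on $T$. We write $o(1)$ for quantities that can be made arbitrarily small in this way, uniformly in $t\ge T$. Implicit constants are independent of $T$ and $N$.

Since the data are bounded, $|\nabla^j\psi|\lesssim t^{-j/2}$. Thus
\begin{equation}\label{psib}
|\beta|\lesssim t^{-1},\qquad|\nabla\psi|\lesssim\min(t^{-1/2},r/t),\qquad|\nabla\psi-\beta\nabla\Pi|\lesssim t^{-3/2}r^2 .
\end{equation}
In the plane, $\int_0^\infty\|e^{t\Delta}h\|_{L^\infty}^2dt\lesssim\|h\|^2$. This follows from Fourier inversion and the $L^2$ boundedness of the Laplace transform. Hence
\begin{equation}\label{psiint}
\int_T^\infty\|\nabla\psi\|_{L^\infty}^2\,dt=o(1).
\end{equation}
By \eqref{beta}, the contribution of $\psi_0$ to $\beta$ is $O(t^{-3})$. The contribution of $\phi$ has one sign and total integral $\ell$, of which only $o(1)$ comes from $[0,T]$. So $\int_T^\infty|\beta|\lesssim1$. Moreover $\sigma(t):=\int_T^t\beta$ stays within $o(1)$ of the interval between $0$ and $\ell$, and $\sigma(\infty)=\ell+o(1)$.

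\smallskip
\emph{Step 2: the bootstrap.} By continuous dependence on $[0,T]$ and the implicit function theorem, we can write $w=\Omega_{q(t)}+g(t)$ near $t=T$, with \eqref{ortho}. We have $q(T)=q^-+o(1)$, $\|\nabla g(T)\|=o(1)$, and
\[
\|g(T)\|+\|\nabla w(T)\|_{L^\infty}+T\cE(T)\le M
\]
for some $M\ge1$ independent of $T,N$. We may assume $\eta_0\le\varepsilon_0/2$. Let $[T,T_1)$ be the maximal interval on which $w$ exists and this decomposition continues, with \eqref{ortho}, $q(t)\in K$ and $\|g\|\le2M$. All estimates below are on this interval.

For $u=e^{\psi J}w$ we have $|\nabla u|\le C+|\nabla g|$, so Lemma~\ref{lem:struwe} applies with a fixed $r_0$. Together with \eqref{GN}, it gives
\begin{equation}\label{Linf}
\|\nabla w\|_{L^\infty}\lesssim1,\qquad\|g\|_{L^\infty}\lesssim\|\nabla g\|^{1/3}.
\end{equation}
Put $m(t):=\|\cT(w)\|+1/t$. By Lemma~\ref{lem:coerHM} and H\"older's inequality,
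\begin{equation}\label{local}
\|g\|_*\lesssim m,\qquad\int\jx^{-2}|g|\lesssim\|\jx^{-2/3}g\|\lesssim m^{1/3}.
\end{equation}
Write $\cF=\beta F_q+\cF_1+\cF_2$, with $\cF_2:=g_2|\nabla\psi|^2(e_2-w_2w)$. Then
\[
|\cF_1|\lesssim\frac{|\nabla\psi-\beta\nabla\Pi|}{\jx^5}+\frac{|\nabla\psi|^2}{\jx^2}+|\nabla\psi|\Big(\frac{|g|}{\jx^3}+\frac{|\nabla g|}{\jx^2}+|g||\nabla g|\Big).
\]
Using \eqref{psib} and $\|g\|_{L^4}\|\nabla g\|_{L^4}\lesssim\|g\|\|\Delta g\|$, we obtain
\begin{equation}\label{Fb}
\|\cF_1\|\lesssim t^{-1/2}m,\qquad|\cF_2|\le|\nabla\psi|^2|g|,\qquad\|\cF\|\lesssim t^{-1}+t^{-1/2}m .
\end{equation}
Differentiating the orthogonality conditions now gives $|\dot q|+\|\p_tg\|\lesssim\|\p_tw\|\lesssim m$.

\smallskip
\emph{Step 3: decay of the tension.} By \eqref{Fb}, for large $T$,
\[
\dot\cE=-\ip{\cT(w)}{\cT(w)+\cF}\le-\tfrac12\|\cT(w)\|^2+Ct^{-2}.
\]
On the other hand, the equation for $\Omega$ and Lemma~\ref{lem:coerHM} give
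\[
0\le2\cE=\|\nabla g\|^2-\int|\nabla\Omega|^2|g|^2\le\|g\|\|\Delta g\|\lesssim\|\cT(w)\| .
\]
Thus $\dot\cE\le-c\cE^2+Ct^{-2}$. Comparison with a large multiple of $1/t$ yields $\cE\lesssim1/t$, and therefore $\int_t^{T_1}m^2\lesssim1/t$. Put $\mathfrak e:=m^2+m^{4/3}$. H\"older's inequality on dyadic intervals gives
\begin{equation}\label{integrable}
\int_T^{T_1}\mathfrak e\,dt\lesssim T^{-1/3}.
\end{equation}
Note also that $t^{-1/2}m\le m^{3/2}\le\mathfrak e$.

\smallskip
\emph{Step 4: the remainder.} We have $|\frac d{dt}\|\nabla g\|^2|\le2\|\Delta g\|\|\p_tg\|\lesssim m^2$. With \eqref{Linf} and \eqref{GN}, this gives
\begin{equation}\label{small}
\|\nabla g\|+\|g\|_{L^4}+\|g\|_{L^\infty}=o(1).
\end{equation}
Since $|g|\le1$, we also have the one-sided bound
\[
\ip{\cT(w)}g=-\|\nabla g\|^2+\frac12\int\big(|\nabla w|^2+|\nabla\Omega|^2\big)|g|^2\le\frac32\int|\nabla\Omega|^2|g|^2\le Cm^2 .
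\]
Pair $\p_tg=\cT(w)+\cF-\sum_j\dot q_jZ_j$ with $g$, and use \eqref{local} and \eqref{Fb}. The result is
\[
\frac d{dt}\|g\|^2\le C\big(\mathfrak e+\|\nabla\psi\|_{L^\infty}^2\big).
\]
By \eqref{psiint} and \eqref{integrable}, $\|g\|\le M+o(1)$.

\smallskip
\emph{Step 5: the law of motion.} As in \cite{GNT}, we correct the parameter by the projection of $g$ onto the kernel. By \eqref{jacobi}, \eqref{tension} and $\Omega\cdot g=-\frac12|g|^2$,
\[
\ip{\cT(w)}{Z^j}=\int(\nabla\Omega\cdot\nabla Z^j)|g|^2+\int(2\nabla\Omega\cdot\nabla g+|\nabla g|^2)\,g\cdot Z^j=O(m^2).
\]
Hence \eqref{force}, \eqref{local} and \eqref{Fb} give
\begin{equation}\label{law}
\frac d{dt}\big(q_j+\ip g{Z^j}\big)=\ip{\cT(w)+\cF}{Z^j}+\ip g{\dot q\cdot\p_qZ^j}=\beta X_j(q)+O(\mathfrak e).
\end{equation}
Since $|\ip g{Z^j}|\lesssim\|g\|_{L^4}$, we obtain $q(t)=q^-+\int_T^t\beta X(q)+o(1)$. Gronwall's inequality yields
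\[
q(t)=\gamma(\sigma(t))+o(1).
\]

All the bootstrap bounds have now been strictly improved. By \eqref{Linf}, the solution cannot break down at $T_1$. Thus $T_1=\infty$. The quantity $\|\nabla g\|^2$ has an integrable derivative and is $O(m)$, so it tends to zero. By \eqref{law}, $q(t)$ converges, and its limit is $q^++o(1)$. The bounds obtained above show that $\psi_0+\phi$ leads to this limit.
\end{proof}

\section{Conclusion}\label{sec:concl}
\begin{proof}[Proof of Theorem~\ref{thm:NLH}]
Let $u$ be given by Proposition~\ref{prop:exact}. Then $\|u(t)-Q^{s(t)}\|_{\dot H^1}\to0$. Put $s_-=\liminf s(t)$ and $s_+=\limsup s(t)$. Since $s(t)$ is continuous, (i) follows after a translation in time.

The quantity $I(Q):=|A(Q)|\,\|Q\|_{L^\infty}$ takes the same value on equivalent solitons. We have $I(Q^s)=|s|\,\|Q^s\|_{L^\infty}$, and the second factor is positive and Lipschitz in $s$. For small $\delta$, $I(Q^s)$ is therefore strictly increasing on $[0,s_+]$. This proves (ii).

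Suppose that \eqref{SRC} holds. Then $N\ge1$. Let $\mathsf g(t)$ be the isometry of $\dot H^1$ applied to $Q_1$ in \eqref{SRC}. The decoupling of the parameters gives $\mathsf g(t)^{-1}u(t)\rightharpoonup Q_1$. For $s\in[0,s_+]$, choose $t_n\to\infty$ with $u(t_n)\to Q^s$. Then $\mathsf g(t_n)^{-1}Q^s\rightharpoonup Q_1\ne0$, so $\log\lambda_1(t_n)$ and $x_1(t_n)$ are bounded. Passing to a convergent subsequence of the parameters, we find that $Q^s$ is equivalent to $Q_1$. As $s$ is arbitrary, this contradicts (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HM}]
Starting from $\psi_0^{(0)}=0$, we construct $\psi_0^{(n)}$ leading to $q^{(n)}=(a_n,b_n)$, such that
\[
q^{(n)}\in\cU\quad(n\text{ even}),\qquad a_n<\tfrac1n,\quad\tfrac12<b_n<2\quad(n\text{ odd}).
\]
To pass from an even index to an odd one, use Lemma~\ref{lem:lines} and Proposition~\ref{prop:move}. Take $\varepsilon$ so small that the integral curve through the new point still meets $\cU$. Another application of Proposition~\ref{prop:move} then returns to $\cU$.

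After the $n$th step choose a time $\tau_n\ge n$ at which the corresponding solution satisfies $\|\nabla(w(\tau_n)-\Omega_{q^{(n)}})\|<1/n$. Existence on $[0,\tau_n]$ and this inequality persist in a $C^4$ neighborhood of $\psi_0^{(n)}$. We take all later increments so small that their sum keeps the data in this neighborhood. We also require the $n$th increment $\phi$ to satisfy $\|\phi\|_{C^{n+4}}+\|\nabla\phi\|\le2^{-n}$.

The limit $\psi_0$ is smooth with bounded derivatives, tends to zero at infinity, and has $\nabla\psi_0\in L^2$. The corresponding solution $w$ is global and smooth, and $\|\nabla(w(\tau_n)-\Omega_{q^{(n)}})\|\to0$. So $u=e^{\psi J}w$ is a smooth global finite energy solution of \eqref{HM}. Since $\|\psi(t)\|_{L^\infty}+\|\nabla\psi(t)\|\to0$, we also have
\[
\|\nabla(u(\tau_n)-\Omega_{q^{(n)}})\|\to0 .
\]

Along a subsequence of even indices, $q^{(n)}$ converges in $\overline\cU\subset(0,\infty)^2$. This gives (i). Along a subsequence of odd indices, $b_n$ converges in $[\frac12,2]$. Partial fractions give
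\[
R_{q^{(n)}}(z)=\sum_{j=1}^4\frac{i^{-j}\lambda_n}{z-z_{j,n}},\qquad z_{j,n}=i^jb_n^{1/4},\qquad\lambda_n=\frac{a_n}{4b_n^{1/4}}\to0 .
\]
Hence $\Omega_{q^{(n)}}(z_{j,n}+\lambda_nz)$ converges smoothly on compact sets to $\Omega^j(z):=\Sigma(i^{-j}/z)$. Each $\Omega^j$ has energy $4\pi$, so the four bubbles account for all of the energy $16\pi$. This gives (ii).
\end{proof}

\end{document}
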